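\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\ra}{\rightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}{{\rm an}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\Hom}{{\rm Hom}}

\title[Strong approximation over real function fields]{Strong approximation
over function fields of real curves}
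\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove strong approximation for log Fano varieties with smooth ample
boundary over the function field of a real curve. The local data must come
from a continuous section over the real locus. If the omitted place is real,
this section must lie in an unbounded component there. No other obstruction
occurs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sect:intro}

Let $F=\bR(B)$ be the function field of a smooth, projective, geometrically
connected real curve. A place of $F$ is a closed point $b\in B$. The
completion $F_b$ is $\bR((t))$ if $b$ is real and $\bC((t))$ otherwise.

Our model is the theorem of Kneser and Platonov \cite[7.12]{PR}: a simply
connected almost simple group over a number field satisfies strong
approximation off a place $v$ exactly when its group of $v$-adic points is
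unbounded. One would like a similar criterion for affine log Fano varieties.
Over function fields of {\em complex} curves, Hassett and Tschinkel \cite{HT}
proved Zariski density of integral points when the boundary is smooth with
positive normal bundle. Strong approximation over these fields was obtained
by Colliot-Th\'el\`ene \cite{CT} for homogeneous spaces of semisimple groups,
and by Chen and Zhu \cite{CZstrong} for complete intersections whose
dimension is at least quadratic in the degrees.

Over {\em real} curves the projective problem was settled recently. Building
on Gournay \cite{Gournay} and Du--Guo--Xie \cite{DGX}, Wu \cite{Wu} proved
that rationally connected varieties have the tight approximation property of
Benoist and Wittenberg \cite{BW}. This construction grafts complete rational
curves into many fibers. Each of them meets any ample divisor, so the
resulting sections have poles at many new places. For affine varieties, the
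closest result we know is that of Chen and Zhu \cite{CZrank}, who construct
an affine line through each rational point of the boundary over fields such
as $\bR$ and $\bR((t))$.

Here we obtain the criterion for integral points.

\begin{theo}
Let $X$ be a smooth projective geometrically connected variety over $F$ of
dimension at least two. Let $D\subset X$ be a smooth ample divisor with
$-(K_X+D)$ ample, and let $v$ be a place of $F$. Then $X\setminus D$
satisfies strong approximation off $v$, subject to two conditions: the data
at real places are compatible with a continuous section over the real locus,
and this section has unbounded type at $v$ if $v$ is real.
\end{theo}

The terms are defined in Section~\ref{sect:models}, and the precise statement
is Theorem~\ref{theo:main}. There is no restriction on the reduction at any
place, the existence of an integral point is part of the conclusion, and the
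continuous section is itself approximated.

Constant families already give concrete consequences. Consider a real
hypersurface in $\bA^N$, $N\ge 3$, of degree $d<N$, whose projective closure
is smooth and transverse to the hyperplane at infinity. Two distinct real
points lie on a real polynomial curve in the hypersurface if and only if they
belong to the same unbounded connected component. Moreover, every loop in the
real locus is a uniform limit of trigonometric polynomial loops in it. The
first statement is an affine counterpart of Koll\'ar's description of
$R$-equivalence over $\bR$ \cite{Kollar99}. Another consequence concerns a
smooth real affine curve with a non-real point at infinity: for $d$ even,
every sum of $d$th powers of regular functions is a sum of $d+1$ of them.

The proof cuts $B(\bC)$ along a graph through $v$, so that the pieces carry
holomorphic sections. Along the graph these are joined by a family of affine
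lines, obtained by deforming rational curves out of $D$. For the parameter on
these lines we substitute a rational function whose only pole is $v$.

\section{Models and main results}
\label{sect:models}

\begin{defi}
A {\em positive pair} $(X,D)$ over a field of characteristic zero consists of
a smooth projective geometrically connected variety of dimension $n\ge 2$ and
a smooth ample divisor which is geometrically rationally connected. We write
$U=X\setminus D$.
\end{defi}

If $D$ is smooth and ample and $-(K_X+D)$ is ample, then $D$ is Fano by
adjunction, so the pair is positive \cite[V.2.13]{Kollar}.

Fix a positive pair over $F$ and a place $v$.

\begin{defi}
Let $S$ be a finite set of places containing $v$, and put
$B^\circ=B\setminus S$. An {\em $S$-model} of $U$ is a closed subscheme
$\cU\subset B^\circ\times\bA^N$, smooth and surjective over $B^\circ$, with
generic fiber $U$.
\end{defi}

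Any affine model of finite type restricts to an $S$-model for suitable $S$,
and integrality at a place $b\in S$ is an open condition on $U(F_b)$. Thus
$S$-models suffice for questions about integral points.

Let $\sigma$ denote complex conjugation; the words {\em invariant} and
{\em equivariant} refer to $\sigma$. We use the same symbol for a set of
places and for its preimage in $B(\bC)$. Let $F_b^{\an}\subset F_b$ be the
henselian subfield of convergent series. The set $U(F_b^{\an})$ is dense in
$U(F_b)$, and consists of the equivariant meromorphic germs of sections
at $b$.

Suppose $b$ is real, with local parameter $t$. For small $\delta$, the
fibration $\cU(\bR)\ra B^\circ(\bR)$ is topologically trivial over each of
the intervals $0<t<\delta$ and $-\delta<t<0$ \cite[9.3.2]{BCR}.

\begin{defi}
A {\em type} at $b$ is a choice of a connected component of $\cU(\bR)$ over
each of these two intervals. A continuous section over $B^\circ(\bR)$ has a
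type at $b$, and so does a point of $U(F_b^{\an})$. A type is
{\em unbounded} if the coordinates of the points of $U(F_b^{\an})$ of that
type have poles of unbounded order.
\end{defi}

All convergent points sufficiently close to a given $x\in U(F_b)$ have the
same type (see Remark~\ref{rema:type}); we call this the type of $x$.

\begin{theo} \label{theo:main}
Let $(X,D)$ be a positive pair over $F$ and $\cU$ an $S$-model of $U$.
Suppose we are given points $x_b\in U(F_b)$ for $b\in S\setminus v$, and a
continuous section $u:B^\circ(\bR)\ra\cU(\bR)$, such that
\begin{itemize}
\item $u$ and $x_b$ have the same type at each real $b\in S\setminus v$;
\item if $v$ is real, the type of $u$ at $v$ is unbounded.
\end{itemize}
Let $K\subset B^\circ(\bR)$ be compact and $\eps>0$. Then there is an
algebraic section $s:B^\circ\ra\cU$ which is arbitrarily close to $x_b$ for
every $b\in S\setminus v$ and satisfies $|s-u|<\eps$ on $K$. We may also
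require that $s=u$ on a given finite subset of $B^\circ(\bR)$.
\end{theo}

\begin{rema}
Both conditions are needed. The first is clear, since $s$ itself is a
continuous section. For the second, suppose that $v$ is real and the type of
$u$ at $v$ is bounded. If $K$ meets both intervals adjacent to $v$, every
close enough approximation $s$ has this type. Its poles along $S$ are then
bounded, so these approximations lie in a finite-dimensional real subspace of
$F^N$. For a non-real place $b\notin S$, such a subspace is closed and
discrete in $F_b^N$, while $U(F_b)$ has no isolated points. Hence the
conclusion fails for $S\cup\{b\}$ and suitable $x_b$.
\end{rema}

\begin{coro} \label{coro:paths}
Let $(X,D)$ be a positive pair over $\bR$.
\begin{enumerate}
\item A continuous path $[0,1]\ra U(\bR)$ in a noncompact connected component
is a uniform limit of real morphisms $\bA^1\ra U$.
\item A continuous loop $S^1\ra U(\bR)$ is a uniform limit of loops in
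$U(\bR)$ whose coordinates are trigonometric polynomials.
\end{enumerate}
In both cases finitely many values can be interpolated.
\end{coro}

\begin{proof}
Use the constant model. For (2), let $B$ be the conic $x^2+y^2=z^2$ and $v$
its place at infinity, which is not real. For (1), take $B=\bP^1$ and
$v=\infty$, and extend the path continuously to $\bR$. The component $Z$
containing the path has a point $e\in D(\bR)$ in its closure. Choose local
coordinates $y_1,\ldots,y_n$ centered at $e$ such that $D=\{y_1=0\}$ and $Z$
contains the side $y_1>0$. The points $(t^{2j},0,\ldots,0)$ show that the
type $(Z,Z)$ is unbounded.
\end{proof}

A bounded real polynomial is constant, so this proves the assertions about
hypersurfaces in the introduction.

If $b$ is not real then $D(F_b^{\an})\neq\emptyset$, because a rationally
connected variety over $\bC(B)$ has a rational point \cite{GHS}. Since $X$ is
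smooth, $U(F_b)\neq\emptyset$ as well. Taking for $v$ any place at infinity,
we obtain an integral Hasse principle:

\begin{coro}
Assume $B(\bR)=\emptyset$, and let $C\subset B$ be a nonempty affine open
subset. Let $(X,D)$ be a positive pair over $F$. An affine model of $U$ of
finite type over $C$ has a section as soon as it has one over each completed
local ring of $C$.
\end{coro}

\begin{coro} \label{coro:powers}
Let $C\subset B$ be a nonempty open subset which omits a non-real place, and
let $d\ge 2$ be even. The following are equivalent for a nonzero
$a\in\bR[C]$:
\begin{enumerate}
\item $a$ is a sum of $d$th powers in $F$;
\item $a\ge 0$ on $C(\bR)$, and $d$ divides the order of $a$ at every real
place of $B$;
\item $a$ is a sum of $d+1$ $d$th powers in $\bR[C]$.
\end{enumerate}
\end{coro}

\begin{proof}
Leading terms of even powers cannot cancel at a real place, so
(3)$\Rightarrow$(1)$\Rightarrow$(2). Assume (2), and let $U$ be defined by
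$$y_1^d+\cdots+y_{d+1}^d=a.$$
Its boundary is the Fermat hypersurface of degree $d$ in $\bP^d$, which is
Fano. Let $v\notin C$ be non-real, and let $S$ consist of $B\setminus C$ and
the zeros of $a$. At a real $b\in S$ take $x_b=(a^{1/d},0,\ldots,0)$. At a
non-real zero of $a$ in $C$ take $x_b=(1,(a-1)^{1/d},0,\ldots,0)$. At the
remaining places take any point. Put $u=(a^{1/d},0,\ldots,0)$. The real
fibers are spheres, so there is only one type at each real place. The $x_b$
with $b\in C$ are integral, and Theorem~\ref{theo:main} gives (3).
\end{proof}

The equivalence of (1) and (2) is due to Becker \cite{Becker}. Sums of
squares on such curves were characterized by Scheiderer \cite{Scheiderer}.
Kowalczyk \cite{Kow} determines which real affine curves have finite higher
Pythagoras numbers. In particular he shows that $\bR[t]$ admits no bound at
all for $d\ge 4$, so the hypothesis on $C$ cannot be dropped.

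We now make some reductions in Theorem~\ref{theo:main}. We may assume that
the $x_b$ are convergent. Since the types agree, we may alter $u$ outside
$K$, and away from the interpolation points, so that it coincides with $x_b$
near each real $b\in S\setminus v$. Call such data {\em prepared}. It
suffices to prove:

\begin{theo}[Prepared case] \label{theo:prepared}
Suppose the data of Theorem~\ref{theo:main} are prepared. Let $K$ be any
compact subset of $B(\bR)\setminus v$ and $\eps>0$. Then there is an
algebraic section $s:B^\circ\ra\cU$, arbitrarily close to each $x_b$, with
$|s-u|<\eps$ on $K\setminus S$.
\end{theo}

In this form {\em we are free to enlarge $S$}. Indeed, at a new place $b$
choose a convergent integral point $x_b$ of $\cU$. If $b$ is real, choose it
through $u(b)$, and change $u$ by a uniformly small amount so that it agrees
with $x_b$ near $b$. A section close to $x_b$ is regular at $b$, and takes
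the value $u(b)$ there if $b$ is real. This also accounts for the
interpolation in Theorem~\ref{theo:main}. By a similar small change we may
assume that the $x_b$ lie in any given dense open subset of $U$.

\section{Free curves and affine lines}
\label{sect:lines}

In this section $(X,D)$ is a positive pair over an arbitrary field $F$ of
characteristic zero. By a {\em henselian extension} we mean a field
$L\supset F$ with a nontrivial henselian valuation. Smooth morphisms are open
on $L$-points. In particular, the $L$-points of a smooth connected
$L$-variety are Zariski dense if there are any.

A morphism $\varphi:\bP^1\ra D$ is {\em free} if $\varphi^*\cT_D$ is globally
generated and {\em very free} if it is ample. We write
$\ev_p(\varphi)=\varphi(p)$. The following is a variant of Koll\'ar's
construction of families with irreducible fibers \cite{Kollar99,Kollar00}.

\begin{prop} \label{prop:M}
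There is an open subscheme $M\subset\Hom(\bP^1,D)$, consisting of very free
curves, such that:
\begin{enumerate}
\item $\ev_0:M\ra D$ is smooth and surjective, with geometrically irreducible
generic fiber;
\item for some dense open $D^\circ\subset D$ we have
$D^\circ(L)\subset\ev_0(M(L))$ for every henselian extension $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cM$ be the stack of three-pointed genus zero stable maps
$\varphi:C\ra D$ which are free on every component. For these,
$H^1(C,\varphi^*\cT_D(-p))=0$ for each smooth point $p\in C$
\cite[II.7.5]{Kollar}. Hence evaluation at the first marked point is a smooth
morphism $\cM\ra D$, and each $\varphi$ can be smoothed keeping its value at
$p$ fixed. If one component is very free, the same vanishing holds after
twisting down by two points of that component, so nearby smoothings are very
free.

Very free curves pass through every geometric point of $D$
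\cite[IV.3.9.4]{Kollar}. Choose a finite union $H$ of components of the
scheme of very free curves such that $\ev_0:H\ra D$ is surjective. Let $\eta$
be the generic point of $D$. Choose a finite reduced subscheme $Z$ of the
fiber $H_\eta$ which meets all its geometric components, and embed $Z$ in
$\bP^1_\eta\setminus\{0,1,\infty\}$. Form a comb $c$ whose handle is
$(\bP^1_\eta;0,1,\infty)$, contracted to $\eta$, and whose teeth are the
curves parametrized by $Z$, attached at their points $0$. This is a rational
point of $\cM_\eta$.

Let $\cM'$ be the connected component of $\cM$ containing $c$. Its generic
fiber over $D$ is smooth and connected and has a rational point, so it is
geometrically irreducible. Let $M\subset\cM'$ be the locus of very free maps
with irreducible domain. The three markings identify $M$ with an open
subscheme of $\Hom(\bP^1,D)$, stable under reparametrization.

We check surjectivity. Let $y\in D(\bar F)$. Since $(\ev_0,\ev_\infty)$ is
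smooth on $H$, there is a geometric point $\varphi$ of $H_\eta$ with
$\varphi(\infty)=y$. One of the teeth of $c$ lies in the same geometric
component of $H_\eta$ as $\varphi$. Replacing it by $\varphi$ gives a comb in
$\cM'$ through $y$. Smoothing this comb while keeping $y$ in the image gives
a member of $M$ through $y$, which we reparametrize.

Finally, $c$ spreads out to a family of combs with very free teeth over a
dense open $D^\circ\subset D$. For $e\in D^\circ(L)$, the $L$-point $c(e)$ of
the smooth stack $\cM'_e$ lifts to a smooth chart \cite[6.3]{LMB}. Since
$M_e$ is dense near $c(e)$, it has an $L$-point.
\end{proof}

We next deform these curves out of $D$. The use of the Atiyah extension is
due to Hassett and Tschinkel \cite{HT}; affine lines were produced in this
way by Chen and Zhu \cite{CZrank}. We need in addition that the lines through
a general point form an irreducible family.

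\begin{prop} \label{prop:W}
There are a smooth affine $F$-variety $W$ and a morphism
$\psi:W\times\bA^1\ra U$ with the following properties, where
$\psi_i=\psi(\cdot,i)$:
\begin{enumerate}
\item $(\psi_0,\psi_1):W\ra U\times U$ is smooth;
\item $\psi_0$ has geometrically irreducible generic fiber, and
$U\setminus\psi_0(W)$ is finite;
\item if $L$ is a henselian extension and $e\in D^\circ(L)$, then
$\psi_0(W(L))$ contains all points of $U(L)$ sufficiently close to $e$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m>0$ be the degree of $\cO_X(D)$ on the curves of $M$, and let $s_D$ be
a section defining $D$. Consider the scheme $P$ of pairs
$$(\varphi,\alpha),\qquad \varphi:\bP^1\ra X,\quad
\alpha:\varphi^*\cO_X(D)\stackrel{\sim}{\ra}\cO_{\bP^1}(m),$$
and the morphism
$$G:P\ra\Gamma(\cO_{\bP^1}(m)),\qquad
(\varphi,\alpha)\mapsto\alpha(\varphi^*s_D).$$
The fiber $G^{-1}(0)$ consists of the pairs for which $\varphi$ maps into
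$D$. It contains, as an open subset, a $\bG_m$-torsor $\tilde M$ over $M$.
For $\varphi\in M$ we have an exact sequence
$$0\ra\varphi^*\cT_D\ra\varphi^*\cT_X\ra\cO_{\bP^1}(m)\ra 0$$
with $H^1(\varphi^*\cT_D)=0$. Thus $P$ and $G$ are smooth along $\tilde M$.

Let $\ell\subset\Gamma(\cO_{\bP^1}(m))$ be the line spanned by a section with
divisor $m\cdot\infty$. The preimage of $D$ under
$\ev_0:G^{-1}(\ell)\ra X$ is the divisor $G^{-1}(0)$. As $\tilde M\ra D$ is
smooth, this morphism is smooth along $\tilde M$.

For $\varphi\in M$, the bundle $\varphi^*\cT_X(-\log D)$ is ample. Indeed,
$$0\ra\cO_{\bP^1}\ra\varphi^*\cT_X(-\log D)\ra\varphi^*\cT_D\ra 0$$
is the pull-back of the Atiyah extension of $\cN_{D/X}$. Since
$\varphi^*\cT_D$ is ample, a quotient line bundle of degree $\le 0$ would
split this sequence. But its pull-back along $d\varphi$ is the Atiyah
extension of $\cO_{\bP^1}(m)$, whose class is $\pm m\neq 0$
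(cf.\ \cite[\S 3]{HT}).

Choose a connected open neighborhood $W^+$ of $\tilde M$ in $G^{-1}(\ell)$ on
which $\ev_0$ is smooth and $\varphi^*\cT_X(-\log D)$ is ample, and such that
$W^+\cap G^{-1}(0)=\tilde M$. It is geometrically irreducible because
$\tilde M$ is. Curves in $W^\circ=W^+\setminus\tilde M$ meet $D$ only at
$\infty$, so they define a morphism $W^\circ\times\bA^1\ra U$. We verify the
three properties for $W^\circ$.

A section of $\varphi^*\cT_X(-\log D)$ gives a first-order deformation of
$\varphi$ which fixes the divisor $\varphi^*D$, hence a tangent vector to
$W^\circ$. By ampleness, the values of such a section at $0$ and $1$ are
arbitrary. This proves (1). Property (3) follows from
Proposition~\ref{prop:M}, since $L$-points of $M$ lift to $\tilde M$ and
$W^+\ra X$ is smooth.

The image of $W^+\ra X$ is open and contains the ample divisor $D$, so its
complement is finite. For the rest of (2) we may assume that $F$ is
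algebraically closed. Let $\pi:X'\ra X$ be the normalization of $X$ in the
algebraic closure of $F(X)$ in $F(W^+)$. We must show that $\deg\pi=1$. The
morphism $W^+\ra X$ factors through $X'$ and has \'etale-local sections
through all its points. As $X'$ is normal, $\pi$ is \'etale along the image
of $W^+$.

Let $D'\subset X'$ be the closure of the image of $\tilde M$. The generic
fiber of $\tilde M\ra D$ is geometrically irreducible, so $D'\ra D$ is finite
and birational, hence an isomorphism. Since $\tilde M\ra D$ is surjective,
$\pi$ is \'etale along all of $D'$. Therefore $D'$ is a connected component
of $\pi^{-1}(D)$. But $\pi^{-1}(D)$ supports an ample divisor and $n\ge 2$,
so it is connected. Thus $\pi^{-1}(D)=D'$ and $\deg\pi=1$.

Finally, $W^\circ$ is quasi-projective, so some torsor $W\ra W^\circ$ under a
vector bundle is affine \cite[1.5]{Jouanolou}. Passing to $W$ preserves all
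three properties.
\end{proof}

\section{Continuous sections}
\label{sect:continuous}

We return to $F=\bR(B)$ and to the data of Theorem~\ref{theo:prepared}. Let
$U^\circ\subset U$ be a dense open subset over which the fibers of $\psi_0$
are geometrically irreducible. After enlarging $S$, we may assume:
\begin{itemize}
\item $(X,D)$ extends to a smooth projective family of positive pairs over
$B^\circ$, with complement $\cU$;
\item $\psi$ extends to $\cW\times\bA^1\ra\cU$, where $\cW$ is affine and
smooth over $\cU\times_{B^\circ}\cU$;
\item $\cU\setminus\psi_0(\cW)$ is finite and \'etale over $B^\circ$;
\item $S\setminus v$ is nonempty and meets every component of $B(\bR)$, and
$x_b\in U^\circ(F_b^{\an})$ for all $b\in S\setminus v$.
\end{itemize}

Two approximation lemmas let us work in ambient coordinates, even near $S$.

\begin{lemm} \label{lemm:tube}
Let $Y\subset\bA^r$ be a smooth closed real subvariety, and let
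$Z\subset Y\times\bA^N$ be closed and smooth over $Y$. There are an
equivariant holomorphic retraction $\rho_Z$ over $Y$, from a neighborhood of
$Z(\bC)$ in $Y(\bC)\times\bC^N$ onto $Z(\bC)$, and an integer $k$ with the
following property. If $p\in Z(\bC)$ and $q\in Y(\bC)\times\bC^N$ satisfy
$|q-p|\le(2+|p|)^{-k}$, then $\rho_Z(q)$ is defined and
$$|\rho_Z(q)-p|\le(2+|p|)^k\,|q-p|.$$
\end{lemm}

\begin{proof}
As $Z$ is affine, $\cT_{Z/Y}\subset\cO_Z^N$ has a complement $\cN$ defined
over $\bR$. The addition map $\cN\ra Y\times\bA^N$ is \'etale along the zero
section. It therefore identifies an invariant semialgebraic neighborhood of
the zero section with a neighborhood of $Z(\bC)$, as in \cite[\S 8.9]{BCR}.
Let $\rho_Z$ be the inverse map followed by the projection to $Z$. For
$|p|\le R$, the width of this neighborhood is bounded below, and the ratio
$|\rho_Z(q)-p|/|q-p|$ is bounded above within half that width. The best
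bounds are semialgebraic functions of $R$, so they are controlled by powers
of $2+R$ \cite[\S 2.6]{BCR}.
\end{proof}

We write $\rho=\rho_{\cU}$, taking $Y=B^\circ$. Let $\omega$ be the distance
to $S$ for an invariant Riemannian metric on $B(\bC)$ of diameter at most
one. Suppose $f$ is a section of $\cU$ bounded by a power of $\omega^{-1}$.
The lemma gives constants $k'$ and $C$ such that, for $\mu\ge k'$ and small
$\eps$,
\begin{equation} \label{eqn:horn}
|a|\le\eps\,\omega^\mu\quad\Longrightarrow\quad
|\rho(f+a)-f|\le C\eps\,\omega^{\mu-k'}.
\end{equation}

\begin{rema} \label{rema:type}
The exponent $k'$ depends only on the order of growth of $f$. Suppose two
convergent points at a real place have poles of bounded order and agree to
sufficiently high order. Applying $\rho$ to the segment between them shows
that they have the same type.
\end{rema}

\begin{lemm} \label{lemm:mergelyan}
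Let $A\subsetneq B(\bC)$ be an invariant compact set without isolated points,
whose complement has finitely many components. Let
$f:A\setminus S\ra\bC^N$ be continuous and equivariant, holomorphic in the
interior, and given by a meromorphic germ near each point of $A\cap S$. For
all $\mu$ and $\eps>0$ there is an equivariant map $f'$, meromorphic near $A$
with poles only in $S$, such that
$$|f'-f|\le\eps\,\omega^\mu\quad\text{on }A\setminus S.$$
If $f$ is a section of $\cU$, we may take $f'$ to be one.
\end{lemm}

\begin{proof}
Delete a point outside $A\cup S$ to get an open Riemann surface. On it choose
a holomorphic function $q$ with divisor $\mu S$. Choose also a meromorphic
map $p$, with poles only in $S$, such that $f-p$ vanishes to order $\mu$
along $A\cap S$. Then $(f-p)/q$ is continuous on $A$ and holomorphic in its
interior. By the Mergelyan--Bishop theorem \cite{Bishop,FFW}, such a map is a
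uniform limit of maps holomorphic near $A$. Multiply an approximation by $q$,
add $p$, and average under $\sigma$. For the last assertion, increase $\mu$,
decrease $\eps$, and apply (\ref{eqn:horn}).
\end{proof}

The hypothesis at $v$ enters only through the next lemma. Let $t$ be a local
parameter at $v$. If $v$ is not real, we work at one of the two points over
$v$ and extend by conjugation.

\begin{lemm} \label{lemm:collar}
There is a holomorphic map $c(t,\zeta)\in X_t(\bC)$, defined for small
$t\neq 0$ and $|\zeta|\le 1$ and meromorphic along $t=0$, such that:
\begin{enumerate}
\item each disc $c(t,\cdot)$ meets $D_t$ only at $\zeta=0$, and transversally;
\item $e=c(\cdot,0)$ lies in $D^\circ(F_v^{\an})$;
\item if $v$ is real, then $c$ is equivariant and $c(\cdot,1)$ has the type
of $u$.
\end{enumerate}
\end{lemm}

\begin{proof}
Cover $X$ by finitely many affine open sets with \'etale coordinates
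$y=(y_1,\ldots,y_n)$ in which $D=\{y_1=0\}$. Spread $y$ out over an open
subset of $B$ and apply Lemma~\ref{lemm:tube} to it. We find that, around a
convergent point $x$ of the chart, $y$ has a holomorphic inverse of
polynomial growth on the region $|y-y(x(t))|\le|t|^\mu$, for $t\neq 0$ small.
The exponent $\mu$ is uniform when $x$ ranges over a bounded subset of the
chart.

If $v$ is not real then $D(F_v^{\an})\neq\emptyset$, so there is a point
$e\in D^\circ(F_v^{\an})$. Let $c(t,\zeta)$ have coordinates
$(\zeta t^{\mu+1},y_2(e),\ldots,y_n(e))$.

Suppose $v$ is real. Since $X$ is projective, $X(F_v^{\an})$ is a union of
bounded subsets of the charts, one for each chart. One of these contains a
sequence of points of the type of $u$ which is unbounded in $U$. The
coordinates of $U$ become regular on the chart after multiplication by a
power of $y_1$, so $y_1$ tends to zero along a subsequence. Choose such a
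point $x$ with $y_1(x)$ of order greater than $\mu$, and let $c(t,\zeta)$
have coordinates
$$(\zeta\,y_1(x),y_2(x),\ldots,y_n(x)).$$
A small preliminary change of $y_2(x),\ldots,y_n(x)$ preserves the type and
ensures (2).
\end{proof}

We say that a section {\em approximates the data} if it is meromorphic along
$S$, its germs along $S\setminus v$ lie in the prescribed open neighborhoods
of the $x_b$, and the supremum of its distance to $u$ on $K\setminus S$ is
less than $\eps$.

\begin{prop} \label{prop:continuous}
There are a continuous equivariant section $f$ of $\cU$ over $B^\circ(\bC)$
and a smoothly bounded invariant compact neighborhood
$\Omega\subsetneq B(\bC)$ of $B(\bR)\cup S$ such that:
\begin{enumerate}
\item $f$ is holomorphic in the interior of $\Omega\setminus S$ and
approximates the data;
\item the germ of $f$ at $v$ lies in $\psi_0(W(F_v^{\an}))$;
\item $f(z)\in\psi_0(\cW)$ for all $z$ outside the interior of $\Omega$.
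\end{enumerate}
\end{prop}

\begin{proof}
The map $\cU(\bC)\ra B^\circ(\bC)$ is a fiber bundle with connected fibers
$U_z$. The group $\pi_1(U_z)$ is finite cyclic, generated by a meridian of
$D_z$. Indeed, $U_z$ is affine, so it is obtained from a punctured tubular
neighborhood of $D_z$ by attaching cells of dimension at least $n\ge 2$
\cite{AF}. The variety $D_z$ is simply connected \cite{Kollar00}, and its
normal bundle has nonzero degree on a rational curve.

For $j\ge 1$ put
$$x_v^{(j)}(t)=\begin{cases} c(t,t^{2j})&\text{if $v$ is real,}\\
c(t,t^{j})&\text{otherwise.}\end{cases}$$
These points tend to $e$, so they lie in $\psi_0(W(F_v^{\an}))$ for $j\gg 0$
by Proposition~\ref{prop:W}. If $v$ is real, alter $u$ outside $K$ so that it
equals $c(t,1)$ near $v$. On a smaller interval, replace this by $x_v^{(j)}$,
interpolating through values $\zeta\in(0,1]$. Let $A$ be the union of
$B(\bR)$ and small closed discs about the points of $S$. Then $u$, the $x_b$
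and $x_v^{(j)}$ define an equivariant section $u_j$ over $A\setminus S$.

We claim that $u_j$ extends to a continuous equivariant section over
$B^\circ(\bC)$ for infinitely many $j$. It extends to an invariant regular
neighborhood of $A$, by Tietze's theorem and the retraction $\rho$. On the
complement $\sigma$ acts freely, with quotient a connected surface $Q$. We
must extend a section of the bundle $\cU(\bC)/\sigma$ from $\partial Q$ to
$Q$. The obstruction lies in the group $H^2(Q,\partial Q;\pi_1(U_z))$, with
local coefficients. As $Q$ is connected, this is a quotient of $\pi_1(U_z)$.
Inserting a meridian into the boundary values changes the obstruction by a
generator.

Passing from $j$ to $j+1$ has exactly this effect, with the same generator
each time. If $v$ is not real, $t$ winds once along a circle about $v$. If
$v$ is real, $t^2$ is positive on the real axis and winds once along a half
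circle. The claim follows.

Fix such a $j\gg 0$ and an extension $f_*$. By Lemma~\ref{lemm:mergelyan},
approximate $u_j$ by a section $f'$ meromorphic near $A$. Put
$$f=\rho\bigl(f_*+\chi\,(f'-f_*)\bigr),$$
where $\chi$ is an invariant cutoff function, equal to one near $A$ and
supported in a small neighborhood of $A$. If the approximation is close
enough, $f$ approximates the data and satisfies (2), because
$\psi_0(W(F_v^{\an}))$ is open. We may also assume that its germs along
$S\setminus v$ lie in $U^\circ$.

Every component of $A$ meets $S$, and the germs of $f$ along $S$ lie in
$\psi_0(W)$. Hence the points near $A$ where $f\notin\psi_0(\cW)$ are
isolated. Choose $\Omega$ small, with boundary avoiding them. The complement
of $\psi_0(\cW)$ is a submanifold of real codimension $2n\ge 4$. An
equivariant perturbation of $f$ outside $\Omega$ therefore achieves (3).
\end{proof}

\section{Prepared case}
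\label{sect:gluing}

We now prove Theorem~\ref{theo:prepared}, starting from the section $f$ of
Proposition~\ref{prop:continuous}. Gluing on a pair of open sets by the
implicit function theorem is a standard technique of Oka theory
\cite[Ch.~5]{Forstneric}.

\subsection*{Discs}
Let $\Lambda$ be the complement of the interior of $\Omega$. It is compact
and disjoint from $B(\bR)\cup S$. There is an $\eps_0>0$ with the following
property:
\begin{quote}
Every $T\subset\Lambda$ of diameter less than $\eps_0$ has a neighborhood
carrying a holomorphic section $f_T$ of $\cU$ such that $(f',f_T)$ lifts
continuously to $\cW$ whenever $f'$ is a continuous section over a subset of
$T$ with $|f'-f|<\eps_0$.
\end{quote}
Indeed, for $z\in\Lambda$ choose $w\in\cW(\bC)$ with $\psi_0(w)=f(z)$. Choose
a local holomorphic section of $\cU$ through $\psi_1(w)$, and a local section
of the submersion $(\psi_0,\psi_1)$ through $w$. This gives the assertion
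near $z$, and we conclude by compactness.

Triangulate $\Lambda$ by pulling back a fine triangulation of
$\Lambda/\sigma$, so that each triangle $T$ has diameter less than $\eps_0$.
Choose the $f_T$ equivariantly. Apply Lemma~\ref{lemm:mergelyan} to $f$ on
the union of $\Omega$ and the edges, and call the resulting section $f_0$. We
may assume that $f_0$ approximates the data, that its germ at $v$ lies in
$\psi_0(W(F_v^{\an}))$, that its germs along $S\setminus v$ lie in $U^\circ$,
and that $|f_0-f|<\eps_0$ on the edges.

In the interior of each triangle $T$ choose, invariantly, a smoothly bounded
closed disc $\Delta_T$. Let $\Delta$ be their union and $A_0$ the complement
of its interior. We take the discs so large that $f_0$ is defined near $A_0$
and $|f_0-f|<\eps_0$ on $\partial\Delta$.

Since $A_0$ is compact and connected and some germ of $f_0$ lies in
$U^\circ$, the fiber of $\psi_0$ over $f_0(z)$ is nonempty and connected for
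all $z\in A_0$ outside a finite invariant set $S'\supset S$.

\subsection*{Affine lines along a graph}
The quotient $B(\bC)/\sigma$ is a connected surface with boundary $B(\bR)$.
In it, join the image of $v$ to the boundary of each disc by a smooth
embedded arc. We arrange that the arcs meet one another, $B(\bR)$ and $S'$
only at $v$, and meet the discs only at their other endpoints. Let
$\Gamma\subset A_0$ be the union of $\partial\Delta$ and the preimages of the
arcs. Every component of $\Gamma$ contains a point over $v$. The components
of $\Gamma\setminus v$ are circles with one arc attached, and $\sigma$
exchanges them in pairs.

There is a continuous equivariant map $g:\Gamma\setminus v\ra\cW(\bC)$ such
that
\begin{itemize}
\item $\psi_0\circ g=f_0$;
\item $\psi_1\circ g=f_T$ on $\partial\Delta_T$;
\item near $v$, $g$ is given by a point of $W(F_v^{\an})$.
\end{itemize}
Indeed, we have such lifts on the circles and near $v$. Over the rest of each
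arc, the pull-back of $\psi_0$ along $f_0$ is a submersion with nonempty
connected fibers. It has local sections. Any two of these can be joined near
a common point using a path in the fiber, since a submersion is trivial near
a compact subset of a fiber. So it has a section with any prescribed end
values. We choose one on one arc of each pair and conjugate.

Put $A_1=\Gamma\cup\Delta$. The sections $\psi_1\circ g$ and $f_T$ together
give a section over $A_1\setminus v$. By Lemma~\ref{lemm:mergelyan},
approximate it by a section $f_1$ meromorphic near $A_1$. Fix a closed
embedding
$$\cW\subset(\cU\times_{B^\circ}\cU)\times\bA^{N'},$$
and approximate the last $N'$ coordinates of $g$ by a map $\xi$ meromorphic
near $\Gamma$. For $y_0,y_1\in\cU_z(\bC)$ and $w\in\bC$ put
$$\Phi(z,y_0,y_1,w)=\psi\bigl(\rho_{\cW}(y_0,y_1,\xi(z)),w\bigr)
\in\cU_z(\bC).$$

If the two approximations are close enough, Lemma~\ref{lemm:tube} gives an
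invariant open neighborhood $V$ of $\Gamma$ and constants $\mu_1$ and
$\eps_1>0$ such that $\Phi$ is defined whenever
$$z\in\overline V\setminus v,\qquad
|y_i-f_i(z)|\le\eps_1\,\omega(z)^{\mu_1}.$$
Near $v$ this holds on a full punctured disc, because the meromorphic germs
$(f_0,f_1,\xi)$ and $g$ agree to high order. The map $\Phi$ is holomorphic
and equivariant, and is bounded by a polynomial in $\omega^{-1}$ and $|w|$.
Since $\rho_{\cW}$ is a retraction over $\cU\times_{B^\circ}\cU$,
\begin{equation} \label{eqn:ends}
\Phi(z,y_0,y_1,0)=y_0,\qquad\Phi(z,y_0,y_1,1)=y_1.
\end{equation}

Shrink $V$ so that $\overline V$ misses $K$, $S\setminus v$ and an interior
point of $\Delta$. Choose an invariant open neighborhood $V'$ of $\Gamma$,
relatively compact in $V$, all of whose components meet $\Gamma$. Put
$$R_0=A_0\setminus\overline{V'},\qquad R_1=\Delta\setminus\overline{V'}.$$
These are open sets with disjoint closures, and $B(\bC)=V\cup R_0\cup R_1$.
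The section $f_i$ is defined near the closure of $V\cup R_i$. The closure of
$V\cap R_i$ misses $S$, and $R_0$ contains $K$ and $S\setminus v$.

\subsection*{Gluing}
Fix $\mu\gg\mu_1$. For an invariant open set $O\subset B(\bC)$, let $H(O)$ be
the real Banach space of equivariant holomorphic maps $a:O\ra\bC^N$ with
$$\|a\|=\sup_O|a|/\omega^\mu<\infty.$$

\begin{lemm} \label{lemm:cousin}
For $i=0,1$, the map
$$H(R_i)\oplus H(V)\ra H(V\cap R_i),\qquad(a,a')\mapsto a'-a,$$
is surjective.
\end{lemm}

\begin{proof}
The set $V\cup R_i$ is not dense in $B(\bC)$, so it is relatively compact in
an open Riemann surface $Y\subset B(\bC)$. We may ignore equivariance and
average at the end. Dividing by a holomorphic function on $Y$ with divisor
$\mu(S\cap Y)$, we may assume $\mu=0$.

Let $\chi$ be a smooth function with compact support in $V$, equal to one
near $\overline{V'}$. Let $r$ be bounded and holomorphic on $V\cap R_i$. The
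form $r\,\bar\partial\chi$ has compact support in $V\cap R_i$. Extend it by
zero, and choose a smooth $\kappa:Y\ra\bC^N$ with
$\bar\partial\kappa=r\,\bar\partial\chi$. Then
$$a=\kappa-\chi r,\qquad a'=\kappa+(1-\chi)r$$
are bounded and holomorphic on $R_i$ and $V$ respectively, where the products
are extended by zero. Their difference is $r$.
\end{proof}

Let $\Pi_i(z)$ be the derivative of $\rho$ at $f_i(z)$ in the direction of
$\bC^N$. It is a projection onto the tangent space of $\cU_z$, holomorphic
and equivariant in $z$. Let $h$ range over the bounded equivariant
holomorphic functions on $V\cap(R_0\cup R_1)$, with the supremum norm, and
let $h_*$ be the function equal to $i$ on $V\cap R_i$. For small
$a_i\in H(R_i)$ and $a_i'\in H(V)$ define
$$E_i=\Pi_i\Bigl(\Phi\bigl(z,\rho(f_0+a_0'),\rho(f_1+a_1'),h\bigr)
-\rho(f_i+a_i)\Bigr)\in\Pi_iH(V\cap R_i).$$
On $V\cap R_i$ these expressions are compositions with fixed holomorphic maps
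defined near compact sets. Thus $E=(E_0,E_1)$ is a continuously
differentiable function of $(a,a',h)$ near $(0,0,h_*)$.

By (\ref{eqn:ends}), $E(0,0,h_*)=0$, and the derivative of $E$ with respect
to $(a,a')$ at this point is
$$(a,a')\mapsto\bigl(\Pi_0(a_0'-a_0),\ \Pi_1(a_1'-a_1)\bigr).$$
This is surjective by Lemma~\ref{lemm:cousin}. A continuously differentiable
map of Banach spaces is open at any point where its derivative is surjective
\cite{Graves}. We apply this to $(a,a',h)\mapsto(E,h)$. It follows that the
equation $E=0$ has a solution $(a,a')$, as small as we like, for every $h$
sufficiently close to $h_*$.

We use Runge's theorem in the following form \cite{Royden,FFW}. If every
component of the complement of a compact set in $B(\bC)\setminus v$ contains
a point over $v$, then functions holomorphic near that set are uniform limits
of rational functions with poles only over $v$. This applies to
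$B(\bC)\setminus V'$ and to the locally constant function equal to $1$ on
$\Delta\setminus V'$ and to $0$ elsewhere. After averaging under $\sigma$, we
obtain $h\in F$, regular away from $v$, whose restriction is as close to
$h_*$ as we like.

Take a small solution $(a,a')$ for such an $h$. The projection $\Pi_i(z)$ is
injective on a neighborhood of $f_i(z)$ in $\cU_z(\bC)$, whose size is
uniform for $z\in V\cap R_i$. Hence $E=0$ implies that the formulas
$$s=\begin{cases}
\rho(f_i+a_i)&\text{on }R_i\setminus S,\\
\Phi\bigl(z,\rho(f_0+a_0'),\rho(f_1+a_1'),h\bigr)&\text{on }V\setminus v
\end{cases}$$
agree on the overlaps. Both are defined on the indicated sets by
(\ref{eqn:horn}). They give an equivariant holomorphic section of $\cU$ over
$B^\circ(\bC)$, bounded by a power of $\omega^{-1}$. Its coordinates are
therefore real rational functions, regular on $B^\circ$.

Finally, (\ref{eqn:horn}) gives
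$$|s-f_0|\le C\,\|a_0\|\,\omega^{\mu-k'}\quad\text{on }R_0\setminus S.$$
For $\mu$ large and $\|a_0\|$ small, $s$ approximates the data because $f_0$
does. This proves Theorem~\ref{theo:prepared}, and with it
Theorem~\ref{theo:main}.

\end{document}
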